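\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\mM}{\mathsf{M}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\convp}{\xrightarrow{\,p\,}}

\title{Absence of first-order phase transitions on Boltzmann planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We put a spin system on a large Boltzmann planar map, sampled first and then frozen, and prove that the randomness of the map alone rules out a latent heat. This holds for every finite-state nearest-neighbour system with finite interaction on the uniform planar map, and for every Potts model on every regular critical Boltzmann map. On the infinite Boltzmann map, the random-cluster measure is unique at all parameters with $Q\ge1$. In the bipartite case the hard-core Gibbs measure is unique at every fugacity. Both decorated maps converge in the quenched local sense.
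\end{abstract}

\section{Introduction}

A planar map is a connected multigraph drawn on the sphere without crossings, considered up to orientation-preserving homeomorphisms. Large random maps serve as discrete random surfaces, and their local structure is well understood. Following work on triangulations~\cite{AS} and bipartite maps~\cite{BS}, Stephenson~\cite{Ste} constructed the local limit $\hat\mM$ of regular critical Boltzmann maps $\mM_n$. Stufler~\cite{Stu} showed that the convergence is quenched: in a single large map, each neighbourhood occurs with an asymptotically deterministic frequency.

This makes it meaningful to use $\mM_n$ as a random lattice, that is, to freeze the map and put a spin system on it. The resulting model differs from the annealed one, where maps are reweighted by their partition function and exact solutions are often available~\cite{AMS,BDG,She}. A basic question is whether the frozen geometry changes the order of phase transitions. On $\mathbb Z^2$, the $Q$-state Potts model has a latent heat for $Q>4$~\cite{DGHMT}. Baillie, Janke and Johnston~\cite{BJJ} predicted from simulations that the latent heat disappears on frozen random cubic planar graphs, see also~\cite{JJ}. This is not expected of every random planar lattice. Simulations on Poisson--Delaunay lattices still show a first-order transition~\cite{JV}, which Barghathi and Vojta~\cite{BV} attribute to Euler's formula suppressing the fluctuations of the degrees. We know of no earlier rigorous answer for random maps.

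This paper proves that Boltzmann maps do remove the latent heat, and that the effect is far more general than the Potts model. On the uniform planar map, the free energy of \emph{every} finite-state nearest-neighbour spin system with finite interaction is continuously differentiable in the temperature. No symmetry or monotonicity is needed, and frustration is allowed. For arbitrary regular critical weights the same holds for all systems with a transitive symmetry group, and for the random-cluster model. See Theorem~\ref{te:main}.

We give two further results. The free and wired random-cluster measures on $\hat\mM$ coincide at all parameters with $Q\ge1$, see Theorem~\ref{te:fk}. On bipartite maps, such as the uniform infinite planar quadrangulation, the hard-core model has a unique Gibbs measure at every fugacity, see Theorem~\ref{te:hc}. In contrast, the hard-core model crystallizes on $\mathbb Z^2$~\cite{Dob} and in annealed models of bipartite maps~\cite{BDG}. Both theorems extend the quenched limit of~\cite{Stu} to decorated maps.

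The mechanism is that of Imry and Ma~\cite{IM}: fluctuations in the bulk of a region compete with the cost of its boundary. Aizenman and Wehr~\cite{AW} made it rigorous on $\mathbb Z^2$ with external disorder, and Dario, Harel and Peled~\cite{DHP} gave finite-volume versions. We take from~\cite{AW} the idea of playing a central limit theorem against a boundary bound. That irregular geometry acts on an antiferromagnet like a random field goes back to Fishman and Aharony~\cite{FA}.

Three things have to be added here. We find independent disorder inside the map itself. We replace translation invariance by a finite argument that works on arbitrary planar graphs. Finally, the disorder is integer valued, so we cannot differentiate with respect to it, and we recover the energy by analytic continuation.

Throughout, ``first order'' refers to the latent heat. We do not prove that the Potts magnetization is continuous, and we do not locate the critical point. Our maps may have loops and multiple edges, as in~\cite{Ste,Stu}, and the proof uses this.

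\section*{Notation}
Graphs may have loops and multiple edges. We write $\mathrm e(G)$ and $\mathrm v(G)$ for the numbers of edges and vertices of $G$. Limits are taken as $n\to\infty$ along the values for which $\mM_n$ is defined. We use $\convp$ for convergence in probability, $\fL$ for laws, and ``whp'' for ``with probability tending to $1$''. The positive constants $c$ and $C$ may change from line to line.

\section*{Index of terminology}
\begin{tabular}{ll}
$F(G,J)$, $X_e$ & Free energy and energy of an edge, Section~\ref{s:models}.\\
Tame, $\cP_V$, cut edge & Separator structure of a planar graph, Section~\ref{s:sep}.\\
Good edge, lens, base, $K_e$ & Decomposition of a map, Section~\ref{s:lens}.\\
Low edge, $\Lambda_e$, $W_e$ & Local influence of the disorder, Section~\ref{s:b}.
\end{tabular}

\section{Preliminaries}

\subsection{Spin systems and the random-cluster model}\label{s:models}

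A \emph{spin system} consists of a finite set $\Sigma$, weights $w:\Sigma\to(0,\infty)$, and a symmetric function $h:\Sigma^2\to\mathbb R$. After an affine change we may assume $0\le h\le1$. Given a finite graph $G$ and couplings $J_e\ge0$ on its edges, the free energy is
\[
F(G,J)=\log\sum_{\sigma}\prod_v w(\sigma_v)\exp\Big(\sum_{e=uv}J_e\,h(\sigma_u,\sigma_v)\Big).
\]
The system is \emph{homogeneous} if the permutations of $\Sigma$ that preserve $w$ and $h$ act transitively. Examples are the clock models and the ferromagnetic and antiferromagnetic Potts models.

For real $Q\ge1$, the \emph{random-cluster model} has free energy
\[
F(G,J)=\log\sum_{\omega\subset E(G)}Q^{k(\omega)}\prod_{e\in\omega}(e^{J_e}-1),
\]
where $k(\omega)$ counts the components of $(V(G),\omega)$. For integer $Q$ this is the free energy of the Potts model. We count the random-cluster model as homogeneous. We write $F(G,\beta)$ when all couplings equal $\beta$.

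The following properties are immediate from the definitions.
\begin{itemize}
\item[(P1)] $F$ is additive over components. An edge with coupling $0$ may be deleted. Parallel edges may be merged by adding their couplings.
\item[(P2)] Fix an edge $e$ and all other couplings. There is a probability vector $\pi$ on a finite set $\cX\subset[0,1]$ with
\[
F|_{J_e=t}-F|_{J_e=0}=\log\sum_{x\in\cX}\pi(x)e^{tx}.
\]
The set $\cX$ depends only on the model and on whether $e$ is a loop. Moreover $\pi(\max\cX)\ge c\exp(-\sum_fJ_f)$, where $f$ runs over the other edges that share an endpoint with $e$.
\item[(P3)] In a homogeneous model, gluing two graphs at one vertex adds their free energies, up to a constant.
\end{itemize}
For a spin system, $\pi$ is the law of $h(\sigma_u,\sigma_v)$ when $J_e=0$. For the random-cluster model, $\cX=\{0,1\}$ and $\pi(1)=a+(1-a)/Q$, where $a$ is the probability that the ends of $e$ are connected when $J_e=0$. We set $X_e=\partial F/\partial J_e$. By (P2), both $X_e$ and $\partial X_e/\partial J_e$ lie in $[0,1]$.

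\subsection{Separators}\label{s:sep}

A connected planar graph with $m$ edges is \emph{$(A,\delta)$-tame} if $m\ge1/\delta$ and there is a set $E_0$ of at most $\delta m$ edges whose deletion leaves $\sum_v\deg(v)^2\le Am$. We fix one such set. For any $\Delta\ge1$, the degrees in the original graph then satisfy
\begin{equation}\label{eq:high}
\sum_{v:\,\deg(v)>\Delta}\deg(v)\le(4A/\Delta+4\delta)\,m .
\end{equation}
To see this, treat separately the vertices at which at least half of the degree comes from $E_0$.

We use a theorem of Gazit and Miller~\cite{GM}, see also~\cite{PSS}. Let a planar graph carry non-negative vertex weights, none above two thirds of the total. Then its vertices split into two parts, each with at most two thirds of the weight, that are joined by at most $C(\sum_v\deg(v)^2)^{1/2}$ edges. Subdividing edges by vertices of weight zero extends this to multigraphs.

\begin{lemma}\label{le:sep}
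An $(A,\delta)$-tame graph has vertex partitions $\cP_V$, $1\le V\le1/\delta$, with the following properties. The partition $\cP_V$ refines $\cP_{V'}$ for $V\le V'$. It has at most $6m/V$ blocks, each with at most $V$ vertices. Call an edge \emph{cut at scale $V$} if it lies in $E_0$ or joins two different blocks of $\cP_V$. Then at most $C_Am/\sqrt V$ edges are cut at scale $V$.
\end{lemma}

\begin{proof}
Delete $E_0$ and split the vertex set recursively, using unit weights. Let $\cP_V$ consist of the maximal sets in this hierarchy with at most $V$ vertices. Unless there is only one block, each block has at least $V/3$ vertices. The graph has at most $2m$ vertices, so the bound on the number of blocks follows.

For $i\ge0$, the sets in the hierarchy with size in $(V(3/2)^i,V(3/2)^{i+1}]$ are disjoint, and there are at most $2m(2/3)^i/V$ of them. By Cauchy--Schwarz, splitting them costs at most $C(2Am^2(2/3)^i/V)^{1/2}$ edges. Sum over $i$ and add $|E_0|\le m/V$.
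\end{proof}

For a block $U\in\cP_V$, we let $E(U)$ be the set of uncut edges inside $U$, and $\partial U$ the set of cut edges with an endpoint in $U$.

\subsection{Recovering a derivative from discrete values}

Given a finite set $\cX\subset[0,1]$ and $c>0$, let $\Psi$ be the set of functions
\[
\psi(t)=\E\log\sum_{x\in\cX}\pi(x)e^{tx},
\]
where $\pi$ is a random probability vector with $\pi(\max\cX)\ge c$ almost surely. All of them satisfy $0\le\psi'\le1$ and $0\le\psi''\le1$.

\begin{lemma}\label{le:analytic}
Let $I\subset(0,\infty)$ be a compact interval and let $T,\eps>0$. There are $k_1\in\mathbb N$ and $\eta>0$ with the following property. If $g$ is the difference of two members of $\Psi$, and some $\beta\in I$ satisfies
\[
|g((k+1)\beta)-g(\beta)|\le\eta\qquad\text{for }1\le k\le k_1,
\]
then $|g'|\le\eps$ on $[0,T]$.
\end{lemma}

\begin{proof}
The admissible laws of $\pi$ form a compact set, and their weak convergence implies locally uniform convergence of $\psi$ and $\psi'$. It therefore suffices to show that $g$ is constant whenever it is constant on $\beta\mathbb N$ for some $\beta>0$.

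Let $x^*=\max\cX$. Each $\psi\in\Psi$ satisfies
\[
\psi(z)=zx^*+\E\log\pi(x^*)+\E\log\Big(1+\sum_{x<x^*}\frac{\pi(x)}{\pi(x^*)}e^{-z(x^*-x)}\Big).
\]
There is $t_0=t_0(\cX,c)$ such that the inner sum has modulus at most $1/2$ for $\operatorname{Re}z>t_0$. The linear term cancels in $g$, so $g$ extends to a bounded holomorphic function on this half-plane. A real arithmetic progression violates the Blaschke condition \cite[Thm.~15.23]{Rud}. Hence $g$ is constant on $(t_0,\infty)$.

For $|\operatorname{Im}z|<1$, the real part of $\sum_x\pi(x)e^{zx}$ is at least $\cos(1)\min(1,e^{\operatorname{Re}z})$. Thus $g$ is real analytic on $\mathbb R$, and so it is constant.
\end{proof}

\section{Boltzmann planar maps}

\subsection{The Boltzmann distribution and its local limit}

Let $\bq=(q_j)_{j\ge1}$ be non-negative weights with $q_j>0$ for some $j\ge3$. The weight $W(M)$ of a map is the product of $q_{\deg(f)}$ over its faces. We assume that $\bq$ is \emph{regular critical} in the sense of~\cite{Mie}. This covers uniform maps and $p$-angulations for all $p\ge3$~\cite{Ste}.

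As in~\cite{Stu}, the Boltzmann map is the rooted, vertex-marked map with law proportional to $W$. We let $\mM_n$ be this map conditioned on having size $n$, where size means the number of vertices, edges, or faces. Omitting the marked vertex from the definition changes the law by $o(1)$ in total variation \cite[Sec.~6.3.5]{Ste}. Let $c_n$ be a uniform half-edge of $\mM_n$. Beyond the summability of the weights, we use only the following facts.
\begin{itemize}
\item[(B1)] There is an infinite, locally finite random map $\hat\mM$ with $\fL((\mM_n,c_n)\mid\mM_n)\convp\fL(\hat\mM)$ in the local topology \cite[Thm.~1]{Stu}.
\item[(B2)] The root degree of $\hat\mM$ has an exponential tail \cite[Sec.~7]{Ste}. We only need that its mean is finite.
\item[(B3)] The Boltzmann map has size $n$ with probability at least $n^{-C}$ for all large admissible $n$. This follows from its encoding by mobiles and \cite[Prop.~2.2]{Ste}.
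\end{itemize}
Since $\hat\mM$ is a limit seen from uniform half-edges, a property that holds almost surely at its root edge holds almost surely at all of its edges \cite[Lem.~2.3]{AL}.

\subsection{Lenses}\label{s:lens}

We now locate independent random variables inside the map. The construction has three variants.
\begin{itemize}
\item[(I)] Suppose $q_2>0$. All edges are called \emph{good}, and a \emph{lens} is a face of degree $2$. We discard the maps in which every face has degree $2$. By (B1), $\mM_n$ is whp not among them.
\item[(II)] Fix $j\ge3$ with $q_j>0$. Call a vertex a \emph{leaf} if it is adjacent to at most one other vertex. An edge is \emph{good} if it is not a loop and each endpoint is adjacent to at least two other vertices that are not leaves.

A \emph{lens} is a disc bounded by two parallel good edges, whose interior contains exactly the following edges, all attached at one endpoint called the \emph{anchor}. If $j$ is even, they are $(j-2)/2$ pendant edges. If $j$ is odd, they are, in clockwise order, $(j-3)/2$ pendant edges and a loop that encloses $(j-1)/2$ pendant edges. All faces inside a lens have degree $j$.
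\item[(III)] Suppose $q_j=0$ for all odd $j$. Give the map one of its two proper black and white colourings, chosen uniformly. Proceed as in (II), but count only lenses with a black anchor.
\end{itemize}
In (II) and (III), every edge on a cycle of length at least $3$ is good. So is every edge of an infinite simple path, apart from the first two. In particular, $\hat\mM$ has good edges.

Collapsing every lens of a map $M$ to a single edge produces its \emph{base} $G$. We write $m=\mathrm e(G)$. In (II) and (III), inserting or collapsing a lens changes neither the set of non-leaves nor the adjacencies between them, so it preserves goodness. The interior of a lens contains no good edge. Hence distinct lenses do not overlap, and collapsing them creates no new ones. A chain of adjacent lenses cannot cover the sphere, because its two endpoints have further non-leaf neighbours. In (I) the corresponding statements are clear.

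Consequently, the maps with base $G$ are obtained by replacing each good edge $e$ of $G$ with an arbitrary chain of $K_e\ge0$ lenses. We set $K_e=0$ for the other edges. Each lens multiplies the weight by the same factor $\theta$, after summing over the choices of anchor. This factor is $q_2$ in (I), $2q_j$ or $2q_j^2$ in (II), and $q_j$ in (III). Summability of the weights forces $\theta<1$.

Let $\P^*$ be the following law. Choose a representative $G$ of an unrooted base together with chains of lenses on its good edges, with probability proportional to $W(M)/|\operatorname{Aut}G|$. By the orbit--stabilizer theorem, the unrooted map $M$ then has law proportional to $W(M)/|\operatorname{Aut}M|$. Given $G$, the variables $K_e$ on the good edges are independent, with
\begin{equation}\label{eq:geom}
\P^*(K_e=k\mid G)=(1-\theta)\theta^k,\qquad k\ge0 .
\end{equation}
From now on, expectations of functions of $K$ refer to \eqref{eq:geom} with $G$ fixed.

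\subsection{Returning to the conditioned map}

The unrooted version of $\mM_n$ is obtained from $\P^*$ by weighting with $\mathrm e(M)\mathrm v(M)$ and conditioning on the size.

\begin{lemma}\label{le:transfer}
\begin{enumerate}
\item[(i)] If an event $\mathcal E$ satisfies $\P^*(\mathcal E\mid G)\le Ce^{-cm}$ for every base $G$, then $\mM_n$ avoids $\mathcal E$ whp.
\item[(ii)] There is a constant $A$ such that, for every $\delta>0$, both $\mM_n$ and its base are $(A,\delta)$-tame whp.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\mathrm e(M)=m+s\sum_eK_e$ for a constant $s$. By a Chernoff bound there is $L$ with $\P^*(\mathrm e(M)=k\mid G)\le e^{-ck}$ for all $k\ge Lm$. Combining this with the hypothesis gives $\P^*(\mathcal E,\ \mathrm e(M)=k)\le Ce^{-ck}$ for all $k$. A map of size $n$ has at least $n-1$ edges. By (B3), the probability of $\mathcal E$ for $\mM_n$ is therefore at most $Cn^C\sum_{k\ge n-1}k^2e^{-ck}$. This proves (i), and also shows that $\mathrm e(\mM_n)\le Lm$ whp.

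Let $d$ be the root degree of $\hat\mM$ and fix $\Delta$. By (B1),
\[
\frac1{2\mathrm e(\mM_n)}\sum_{\deg(v)\le\Delta}\deg(v)^2\convp\E[d;\,d\le\Delta],\qquad
\frac1{2\mathrm e(\mM_n)}\sum_{\deg(v)>\Delta}\deg(v)\convp\P(d>\Delta).
\]
Take $\Delta$ large, and let $E_0$ consist of the edges at vertices of degree above $\Delta$ in $\mM_n$. Since the base is a subgraph of $\mM_n$, (ii) follows with $A=L(2\E d+1)$, which is finite by (B2).
\end{proof}

\section{Absence of latent heat}

\begin{theorem}\label{te:main}
Let $\bq$ be regular critical. Consider either
\begin{enumerate}
\item[(a)] an arbitrary spin system, assuming that $q_2>0$, or
\item[(b)] a homogeneous spin system, or the random-cluster model with $Q\ge1$.
\end{enumerate}
There is a deterministic function $f$ such that
\[
\frac{F(\mM_n,\beta)}{\mathrm e(\mM_n)}\convp f(\beta)\qquad\text{for all }\beta>0,
\]
and $f$ is continuously differentiable on $(0,\infty)$.
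\end{theorem}

For the random-cluster model the theorem also holds on the dual maps. Indeed, if $(e^\beta-1)(e^{\beta^*}-1)=Q$, then
\[
F(M^*,\beta^*)=F(M,\beta)+\mathrm e(M)\log(e^{\beta^*}-1)+(1-\mathrm v(M))\log Q,
\]
and $\mathrm v(\mM_n)/\mathrm e(\mM_n)$ converges by (B1). Thus no Potts model has a latent heat on the cubic maps dual to Boltzmann triangulations. This is the prediction of~\cite{BJJ} for that ensemble of cubic graphs.

\subsection{Proof strategy}

We use variant (I) in case (a), and variant (II) in case (b). By (P1) and (P3),
\begin{equation}\label{eq:reduce}
F(M,\beta)=F\big(G,\beta(1+K)\big)+a(\beta)\sum_eK_e .
\end{equation}
Here $a$ is a smooth function that accounts for the pendant edges and the loop inside a lens, and $a=0$ in case (a). We write $X_e(\beta)$ for the value of $X_e$ in $G$ at the couplings $\beta(1+K)$. We prove three claims.
\begin{enumerate}
\item[a)] The limit $f$ exists.
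\item[b)] If two free energies differ on each block only by boundary terms, then they respond in almost the same way to the disorder near a typical edge.
\item[c)] Let $I\subset(0,\infty)$ be a compact interval, and let $A,\eps>0$. There is $\delta>0$ such that for every $(A,\delta)$-tame base, and all $\beta,\tilde\beta\in I$ with $|\beta-\tilde\beta|\le\delta$,
\begin{equation}\label{eq:equi}
\sum_e\big|\E\big[(1+K_e)(X_e(\beta)-X_e(\tilde\beta))\big]\big|\le\eps m .
\end{equation}
\end{enumerate}

Let us first deduce the theorem. Changing one $K_e$ by $1$ changes \eqref{eq:reduce} by a bounded amount. The differences of its Doob martingale are thus bounded by $C(1+K_e)$. Hence deviations of order $m$ from the mean have probability $O(e^{-cm})$. By Lemma~\ref{le:transfer}, for each fixed $\beta$ the quantity $F(\mM_n,\beta)$ is within $o(m)$, in probability, of the mean of \eqref{eq:reduce} given the base. The base is also tame whp.

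The derivative of $\E F(G,\beta(1+K))$ is $\sum_e\E[(1+K_e)X_e(\beta)]$. Since $m\le\mathrm e(\mM_n)$, claims a) and c) yield
\[
|f(\beta+t)-2f(\beta)+f(\beta-t)|\le\eps t+Ct^2\qquad\text{for }0<t\le\delta,\ \beta\pm t\in I.
\]
The function $f$ is convex in $\beta$ for spin systems, and in $\log(e^\beta-1)$ for the random-cluster model. It therefore has one-sided derivatives, and the display shows that they agree. A differentiable convex function is continuously differentiable, so the theorem follows.

\subsection{Claim a)}

Deleting an edge changes $F(\cdot,\beta)$ by at most $\beta$. By (B1) we may therefore delete all edges at vertices of degree above $\Delta$, with a normalized error that vanishes as $\Delta\to\infty$. In the resulting graphs, the ratio $\mathrm v/\mathrm e(\mM_n)$ and the empirical distributions of vertex neighbourhoods converge in probability to deterministic limits.

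We apply a theorem of Newman and Sohler \cite[Thm.~3.1]{NS}. Given $\Delta$ and $\eps$, there are $r$ and $\eta$ with the following property. Take two simple planar graphs with the same large number $v$ of vertices and degrees at most $\Delta$. If their distributions of $r$-neighbourhoods are $\eta$-close, then changing at most $\eps v$ edges makes them isomorphic. Multigraphs are covered by encoding each edge as a path of length four, and marking each original vertex with a pendant triangle.

Take independent samples with large indices $n$ and $n'$, and form disjoint unions of copies of each so that the sizes match. By additivity, their normalized free energies are close whp. Hence the normalized free energy converges in probability to a constant. This verifies Claim a).

\subsection{Claim b)}\label{s:b}

Given $\Delta$, call an edge of $G$ \emph{low} if both endpoints have degree at most $\Delta$. For a good edge $e$, let $\Lambda_e$ be the set of good edges that share an endpoint with $e$, including $e$ itself. For a function $D$ of $K$, put
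\[
W_e=\E[D\mid K_f,\ f\in\Lambda_e]-\E[D\mid K_f,\ f\in\Lambda_e\setminus\{e\}].
\]

\begin{proposition}\label{pr:round}
Fix $\theta\in(0,1)$, $A,\Delta\ge1$ and $\eps>0$. There is an integer $R$ such that the following holds for all sufficiently small $\delta\le1/R$. Let $G$ be $(A,\delta)$-tame, and let $D$ satisfy:
\begin{itemize}
\item[(D1)] Changing one $K_e$ by $1$ changes $D$ by at most $A$.
\item[(D2)] For each $V\le R$ and $U\in\cP_V$, there is a function $D^U$ of $K$ that does not depend on $(K_e)_{e\in E(U)}$ and satisfies
\[
|D-D^U|\le A\sum_{e\in\partial U}(1+K_e)+\delta\sum_{e\in E(U)}(1+K_e).
\]
\end{itemize}
Then at most $\eps m$ low good edges have $\E W_e^2>\eps$.
\end{proposition}

\begin{proof}
Constants in this proof depend only on $\theta,A,\Delta$. By Lemma~\ref{le:sep}, we may choose $V_1$ so that at most $\eps m/2$ low edges share an endpoint with an edge cut at scale $V_1$. Put $V_i=\rho^{i-1}V_1$ for $1\le i\le N$, and $R=V_N$. The integers $\rho$ and $N$ are chosen below.

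For a block $U$, let $B(U)$ be the set of good edges in $E(U)$ that have at least one endpoint of degree at most $\Delta$. Thus $|B(U)|\le\Delta|U|$. Define
\[
Y_U=\E[D\mid K_e,\ e\in B(U)]-\E D,\qquad v_i=\frac1m\sum_{U\in\cP_{V_i}}\E Y_U^2 .
\]
The main task is to prove that $v_1\le\eps_1:=\eps^2/(4\Delta)$.

\emph{Step 1: upper bounds.} By (D1) and Burkholder's inequality,
\begin{equation}\label{eq:mom}
\E Y_U^2\le C|B(U)|,\qquad\E Y_U^4\le C|B(U)|^2 .
\end{equation}
In particular $v_i\le C$. By (D2),
\begin{equation}\label{eq:bd}
|Y_U|\le b_U+Z_U,\qquad b_U=C|\partial U|+C\delta|E(U)|,\qquad Z_U=\delta\sum_{e\in B(U)}K_e .
\end{equation}
At each scale $V\le R$, Lemma~\ref{le:sep} and $\delta\le1/R$ give
\begin{equation}\label{eq:sums}
\sum_{U\in\cP_V}b_U\le\frac{Cm}{\sqrt V},\qquad\sum_{U\in\cP_V}\E Z_U^2\le C\delta^2Rm .
\end{equation}

\emph{Step 2: a scale at which $D$ is almost additive.} For $U\in\cP_{V_{i+1}}$, let $S_U$ be the sum of $Y_{U'}$ over the blocks $U'\in\cP_{V_i}$ contained in $U$. Its terms are independent and centred. Each $Y_{U'}$ is the conditional expectation of $Y_U$ given the variables in $B(U')$, so $\E(Y_U-S_U)^2=\E Y_U^2-\E S_U^2$. Summing gives
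\begin{equation}\label{eq:incr}
\sum_{U\in\cP_{V_{i+1}}}\E(Y_U-S_U)^2=(v_{i+1}-v_i)\,m .
\end{equation}
Hence $(v_i)$ is non-decreasing, and some $i<N$ satisfies $v_{i+1}-v_i\le C/N$. Fix such an $i$ and write $V=V_{i+1}$.

\emph{Step 3: Gaussian fluctuations exceed the boundary.} Suppose that $v_1>\eps_1$. Then $\sum_U\E S_U^2=v_im>\eps_1m$. There are at most $6m/V$ blocks, and each has $\E S_U^2\le CV$. Hence at least $\alpha m/V$ blocks satisfy $\E S_U^2\ge\eps_1V/12$, where $\alpha=c\eps_1$. By \eqref{eq:sums}, at least half of these also satisfy $b_U\le H\sqrt V$, where $H=C/\alpha$. Call such blocks \emph{active}.

By \eqref{eq:mom}, the fourth moments of the terms of $S_U$ sum to at most $CV_iV=CV^2/\rho$. For an active block, the Lyapunov ratio of $S_U$ is therefore at most $C/(\rho\eps_1^2)$. By the central limit theorem, we may choose $\rho$ and $\gamma>0$, depending only on $\eps_1$ and the constants, so that
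\[
\P\big(|S_U|\ge(H+1)\sqrt V\big)\ge\gamma\qquad\text{for every active block }U.
\]
On this event,\[
|S_U-Y_U|+Z_U\ge|S_U|-b_U\ge\sqrt V
\]
by \eqref{eq:bd}. We square, take expectations, and sum over the active blocks. By \eqref{eq:sums} and \eqref{eq:incr},
\[
\alpha\gamma/2\le C/N+C\delta^2R .
\]
This is false if we choose first $N$ large and then $\delta$ small. Thus $v_1\le\eps_1$.

\emph{Step 4: single edges.} Let $D=\sum_TD_T$ be the orthogonal Hoeffding decomposition, indexed by sets $T$ of good edges. Then
\[
Y_U=\sum_{\emptyset\ne T\subset B(U)}D_T,\qquad W_e=\sum_{e\in T\subset\Lambda_e}D_T .
\]
Consider the low good edges $e$ that share no endpoint with an edge cut at scale $V_1$. Each of them has $|\Lambda_e|\le2\Delta$ and $\Lambda_e\subset B(U)$ for some $U\in\cP_{V_1}$. Each set $T$ occurs in $W_e$ for at most $2\Delta$ such edges. So their values $\E W_e^2$ sum to at most $2\Delta v_1m\le\eps^2m/2$, and at most $\eps m/2$ of them exceed $\eps$.
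\end{proof}

This verifies Claim b).

\subsection{Claim c)}

We prove \eqref{eq:equi} with $C\eps$ in place of $\eps$, where $C$ does not depend on $\eps$. Choose $\Delta\ge A/\eps$, and assume $\delta\le\eps/\Delta$. By \eqref{eq:high}, the edges that are not low contribute at most $C\eps m$.

Edges that are not good occur only in case (b). Such an edge lies on no cycle of length at least $3$. It is thus a loop, or it forms a block of the graph together with its parallel edges, none of which is good. By (P3), $X_e(\beta)$ may be computed within that block. If $e$ is low, then $X_e$ is $\Delta$-Lipschitz in $\beta$, and $e$ contributes at most $\eps$.

For the low good edges, we apply Proposition~\ref{pr:round} to
\[
D=F\big(G,\beta(1+K)\big)-F\big(G,\tilde\beta(1+K)\big).
\]
We increase $A$ so that $A\ge2\max I$. Then (D1) holds. For (D2), let $D^U$ be the same difference computed on $G-U$. Deleting $\partial U$ changes $D$ by at most $A\sum_{\partial U}(1+K_e)$. The graph $(U,E(U))$ that is split off contributes at most $|\beta-\tilde\beta|\sum_{E(U)}(1+K_e)$ in absolute value. So (D2) holds.

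Choose $k_0$ such that every low good edge satisfies
\[
\E\big[(1+K_e)\,\mathbf 1\{\max_{f\in\Lambda_e}K_f>k_0\}\big]\le\eps .
\]
Fix such an edge, and condition on $(K_f)_{f\in\Lambda_e\setminus\{e\}}=\kappa$, where all entries of $\kappa$ are at most $k_0$. The vector $\pi$ in (P2) is then a random vector that is independent of $K_e$. It satisfies $\pi(\max\cX)\ge c$, with $c$ depending only on the model, $I$, $\Delta$ and $k_0$.

Let $\psi,\tilde\psi\in\Psi$ be the functions that this vector defines at the parameters $\beta$ and $\tilde\beta$. Viewing $W_e$ as a function of $\kappa$ and $K_e$, we obtain from (P2)
\begin{align}
W_e(\kappa,k)-W_e(\kappa,0)&=\psi((k+1)\beta)-\psi(\beta)-\tilde\psi((k+1)\tilde\beta)+\tilde\psi(\tilde\beta),\label{eq:W}\\
\E[X_e(\beta)-X_e(\tilde\beta)\mid\kappa,\,K_e=k]&=\psi'((k+1)\beta)-\tilde\psi'((k+1)\tilde\beta).\label{eq:X}
\end{align}

Take $k_1$ and $\eta$ from Lemma~\ref{le:analytic}, with $T=(k_0+1)\max I$. Each pair $(\kappa,k)$ with $k\le k_1$ has probability bounded below, uniformly in $G$ and $e$. Hence there is $\eps'\in(0,\eps)$ such that $\E W_e^2\le\eps'$ forces \eqref{eq:W} to be at most $\eta/2$ in absolute value for all these pairs.

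Suppose that $\E W_e^2\le\eps'$. If $(k_1+2)\delta\le\eta/2$, then $g=\psi-\tilde\psi$ satisfies the hypothesis of Lemma~\ref{le:analytic}. So \eqref{eq:X} is at most $\eps+(k_0+1)\delta$ in absolute value for all $k\le k_0$. For small $\delta$, the edge $e$ therefore contributes at most $C\eps$ to \eqref{eq:equi}.

By Proposition~\ref{pr:round}, applied with $\eps'$, at most $\eps'm$ low good edges have $\E W_e^2>\eps'$ once $\delta$ is small enough. Each of them contributes at most $1/(1-\theta)$. This verifies Claim c) and completes the proof of Theorem~\ref{te:main}.

\section{Quenched local convergence of the random-cluster model}

Let $\phi^0$ and $\phi^1$ be the free and wired random-cluster measures on $\hat\mM$ with parameters $p=1-e^{-\beta}$ and $Q$. Let $\omega_n$ be sampled from the random-cluster measure on $\mM_n$ with the same parameters.

\begin{theorem}\label{te:fk}
Let $\bq$ be regular critical, $Q\ge1$ and $0<p<1$. Then $\phi^0=\phi^1$ almost surely. If $\hat\omega$ is sampled from this measure, then
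\[
\fL\big((\mM_n,\omega_n,c_n)\mid\mM_n,\omega_n\big)\convp\fL(\hat\mM,\hat\omega)
\]
in the local topology for maps with marked edges.
\end{theorem}

\begin{proof}
Write $\phi^0_R(e)$ and $\phi^1_R(e)$ for the probabilities that $e$ is open under the free and wired measures on the ball of radius $R$ around its origin. We use the comparison of boundary conditions \cite[Ch.~4]{Gri}. Given any configuration outside a subgraph, the law inside lies stochastically between the free and wired measures.

By Lemmas~\ref{le:sep} and~\ref{le:transfer}, whp $\mM_n$ has a partition into blocks of at most $R$ vertices with at most $C\mathrm e(\mM_n)/\sqrt R$ cut edges. Let $F^0$ be the free energy after deleting the cut edges. Let $F^1$ be the free energy after also identifying all their endpoints. Both are within $C\mathrm e(\mM_n)/\sqrt R$ of $F(\mM_n,\beta)$, locally uniformly in $\beta$.

Both are convex in $\log(e^\beta-1)$, and their derivatives in this variable are the expected numbers of open edges. By Theorem~\ref{te:main}, $f$ is differentiable. So these expected numbers differ whp by at most $\eps_R\,\mathrm e(\mM_n)$, where $\eps_R\to0$ as $R\to\infty$.

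An uncut edge $e$ is open with probability at most $\phi^0_R(e)$ in the first model, and at least $\phi^1_R(e)$ in the second. By (B1), the root edge $e$ of $\hat\mM$ thus satisfies
\[
\E[\phi^1_R(e)-\phi^0_R(e)]\le\eps_R+C/\sqrt R .
\]
Letting $R\to\infty$ shows that $\phi^0$ and $\phi^1$ have the same marginal at the root edge, and hence at every edge. Since they are stochastically ordered, they are equal.

For the convergence, consider an event that prescribes a neighbourhood of the root and requires certain of its edges to be open. Such events determine convergence. Given $\mM_n$ and any configuration outside the ball of radius $R$ around $c_n$, the probability of this event lies between its free and wired values on the ball. Two independent uniform half-edges have disjoint balls whp. We apply (B1) and then let $R\to\infty$. This shows that the first and second moments of the empirical frequency of the event converge to its probability under $\fL(\hat\mM,\hat\omega)$ and to the square of that probability.
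\end{proof}

\section{The hard-core model on bipartite maps}

The hard-core measure $\mu_H$ with fugacity $\lambda>0$ on a finite graph $H$ selects an independent set $\mathsf I$ with probability proportional to $\lambda^{|\mathsf I|}$. Vertices in $\mathsf I$ are called occupied, and the others vacant.

\begin{theorem}\label{te:hc}
Let $\bq$ be regular critical with $q_j=0$ for all odd $j$, and let $\lambda>0$. Almost surely, the hard-core model on $\hat\mM$ has a unique Gibbs measure. If $\hat{\mathsf I}$ is sampled from it and $\mathsf I_n$ from $\mu_{\mM_n}$, then
\[
\fL\big((\mM_n,\mathsf I_n,c_n)\mid\mM_n,\mathsf I_n\big)\convp\fL(\hat\mM,\hat{\mathsf I}).
\]
\end{theorem}

\begin{proof}
On a bipartite graph, the model is monotone for the order in which occupying black vertices and vacating white vertices are increasing~\cite{vdBS}. All Gibbs measures lie between two extremal ones, $\mu^-\le\mu^+$. Let $B_r(u)$ be the ball of radius $r$ around $u$, and for even $r$ put
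\[
g_r(u)=\mu_{B_r(u)}(u\in\mathsf I)-\mu_{B_{r+1}(u)}(u\in\mathsf I).
\]
These two balls realize the two extremal boundary conditions. So $g_r(u)$ decreases to $g_\infty(u)=|\mu^+(u\in\mathsf I)-\mu^-(u\in\mathsf I)|$.

\emph{Step 1: lenses act as a random field.} We use variant (III), with $\ell=(j-2)/2\ge1$. Let $u_e$ be the black endpoint of $e$. Summing over the pendant vertices inside lenses leaves a hard-core model on the base $G$. In it, white vertices have fugacity $\lambda$, and a black vertex $u$ has fugacity
\[
\lambda\,(1+\lambda)^{-\ell\sum_{e:\,u_e=u}K_e}.
\]

Fix $\Delta$ and $\eps\in(0,1)$. Take $A$ from Lemma~\ref{le:transfer}, increased so that $A\ge4\ell\log(1+\lambda)$. Take $R$ and $\delta$ from Proposition~\ref{pr:round}, and let $G$ be $(A,\delta)$-tame. Let $S$ be the set of endpoints of edges cut at scale $R$. Let $F^+$ be the logarithm of the partition function of the above model after deleting the white vertices of $S$. Define $F^-$ by deleting the black vertices of $S$ instead. Let $\pi^\pm(u)$ be the corresponding occupation probabilities, which are $0$ for a deleted vertex.

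In both models every cut edge has lost an endpoint, so each component lies within a block of $\cP_R$. Fix an even $r\ge R+2$. In the map $M$, the two models correspond to making white or black vertices vacant around the component of $u$, which lies well inside $B_r(u)$. By monotonicity, every black vertex $u$ of $G$ satisfies
\begin{equation}\label{eq:gap}
0\le g_r(u)\le\pi^+(u)-\pi^-(u),
\end{equation}
where $g_r$ is computed in $M$.

\emph{Step 2: the two boundary conditions agree.} Let $D=F^+-F^-$. Put $a=1-(1+\lambda)^{-\ell}$. Increasing $K_e$ by $1$ changes $F^\pm$ by $\log(1-a\pi^\pm(u_e))$. This gives (D1), and also
\begin{equation}\label{eq:inc}
D(K)-D(K+\mathbf 1_e)\ge a\,\big(\pi^+(u_e)-\pi^-(u_e)\big).
\end{equation}

For (D2), let $U\in\cP_V$ with $V\le R$. Delete all vertices of $U$ that are incident with $\partial U$. They include $S\cap U$, and each deletion changes $F^\pm$ by at most $\log(1+\lambda)$. What remains of $U$ is detached from the rest and contributes equally to $F^+$ and $F^-$. So (D2) holds, with $D^U$ the difference computed on $G-U$.

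By \eqref{eq:geom},
\[
\E[D(K+\mathbf 1_e)-D(K)]=\E\big[W_e\,(\theta^{-1}\mathbf 1\{K_e\ge1\}-1)\big].
\]
Proposition~\ref{pr:round} and \eqref{eq:inc} now show that
\[
\Gamma=\sum_{e\text{ low and good}}\big(\pi^+(u_e)-\pi^-(u_e)\big)
\]
has mean at most $C\sqrt\eps\,m$, with $C$ independent of $\eps$. Group the terms according to the block of $\cP_R$ that contains $u_e$. The groups are independent, and each has at most $\Delta R$ terms. By Hoeffding's inequality and Lemma~\ref{le:transfer}, whp $\Gamma\le C\sqrt\eps\,m$ for $\mM_n$ as well.

\emph{Step 3: passing to the limit.} Consider the good edges of $\mM_n$ whose endpoints have degree at most $\Delta$. Each comes from a low good edge of the base, and at most $\Delta$ come from the same one. Goodness is a local property. By \eqref{eq:gap} and (B1), the root edge $uv$ of $\hat\mM$ therefore satisfies
\[
\E\big[\min(g_\infty(u),g_\infty(v));\ uv\text{ is good},\ \deg u\le\Delta,\ \deg v\le\Delta\big]\le C\Delta\sqrt\eps .
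\]
Let $\eps\to0$ and then $\Delta\to\infty$. Almost surely, every good edge of $\hat\mM$ has an endpoint at which $g_\infty$ vanishes. Since good edges exist, $g_\infty(v)=0$ for some vertex $v$.

This propagates to each neighbour $u$ of $v$. Indeed,
\[
\mu^\pm(v\in\mathsf I)=\mu^\pm(u\notin\mathsf I)\,\mu^\pm(v\in\mathsf I\mid u\notin\mathsf I).
\]
Both factors are positive, and both are ordered in the same direction when $\mu^+$ is compared with $\mu^-$. Equality of the products forces $g_\infty(u)=0$. By connectedness, $\mu^+$ and $\mu^-$ have the same marginals everywhere, so they coincide.

The quenched convergence follows from the two-moment argument in the proof of Theorem~\ref{te:fk}. We apply it to the monotone events that require given vertices at even distance from the root to be occupied, and given vertices at odd distance to be vacant.
\end{proof}

\section{Random planar maps with vertex weights}

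For $t>0$, let $\mM^t_n$ be the rooted planar map with $n$ edges whose law is proportional to $t^{\mathrm v(M)}$. The case $t=1$ is the uniform planar map. By \cite[Proof of Thm.~2]{Stu}, $\mM_n^t$ is within $o(1)$ in total variation of a regular critical Boltzmann map with all weights positive. So case (a) of Theorem~\ref{te:main} applies.

\begin{corollary}
For every $t>0$ and every spin system, $n^{-1}F(\mM^t_n,\beta)$ converges in probability to a continuously differentiable function of $\beta>0$. Moreover, for every $Q\ge1$, consider the random-cluster model on the uniform planar map at the self-dual point $p=\sqrt Q/(1+\sqrt Q)$. Its proportion of open edges converges in probability to $1/2$.
\end{corollary}

\begin{proof}
The first statement is Theorem~\ref{te:main}. By Theorem~\ref{te:fk}, the proportion of open edges converges in probability to a constant. Planar duality preserves the law of the uniform map and, at the self-dual point, exchanges open and closed edges. So the mean proportion is $1/2$.
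\end{proof}

On $\mathbb Z^2$ with $Q>4$, the edge density jumps across $1/2$ at the self-dual point~\cite{DGHMT}. On the uniform planar map it passes through $1/2$ continuously for every $Q\ge1$. The model still has a percolation transition there. Bernoulli bond percolation on the limit map has threshold $1/2$~\cite{MN}, so the comparison inequalities of~\cite{Gri} place the random-cluster threshold in $[1/2,\,Q/(Q+1)]$. We leave open whether it equals the self-dual point.

\end{document}
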